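\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\tH}{\widetilde H}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\coh}{\operatorname{Coh}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rhom}{\mathbf R\mathcal Hom}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ch}{\operatorname{ch}}
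\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\claim}[2]{\par\smallskip\noindent\textbf{Claim #1.} \textit{#2}\par\noindent}

\begin{document}

\title[K\"ahler Moduli Spaces of Stable Objects]{Bridgeland Stable Moduli Spaces on Complex 2-Tori and K3 Surfaces are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct moduli spaces of Bridgeland stable objects on complex 2-tori and K3 surfaces which need not be algebraic. For a primitive Mukai vector of positive square and a generic stability condition (in the distinguished component, for a K3 surface) we obtain a compact hyperk\"ahler manifold, which is projective exactly when the surface is. We show that the Bayer--Macr\`i classes are K\"ahler and, for K3 surfaces, that every bimeromorphic hyperk\"ahler model occurs.
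\end{abstract}

\maketitle

\section*{Introduction}
Let $X$ be a complex torus of dimension two or a K3 surface. We do not assume that $X$ is algebraic. Let $\sigma$ be a Bridgeland stability condition on its derived category $D(X)$. Fix a Mukai vector $v$ and a phase $\phi$ compatible with its central charge. We are interested in the sheafification of the functor
\begin{equation}\label{e:functor}
\Sigma\mapsto\left\{e\text{ perfect on }X\times\Sigma:
\begin{matrix}\text{each derived fibre $e_s$ is $\sigma$-stable,}\\
\text{of Mukai vector $v$ and phase $\phi$}\end{matrix}\right\}\Big/\cong
\end{equation}
on complex spaces $\Sigma$. A space representing it is denoted by $M_\sigma(v)$.

Maciocia and Meachan \cite[Theorem 3.1]{MM11} proved that, away from the walls, these spaces are smooth and projective when $(X,\ell)$ is a principally polarized abelian surface of Picard rank one, $v=(1,2\ell,4-n)$ and $\sigma$ lies on a certain ray. This was extended to all primitive vectors and generic stability conditions on abelian surfaces in \cite{MYY14,Yos16}, and on projective K3 surfaces in \cite{BM14a}. For projective varieties much more is now known. Proper moduli spaces are constructed in every dimension in \cite{LLL26}, and the Bayer--Macr\`i divisor on them is shown to be ample in \cite{NTT26,Pro26}.

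We remove the hypothesis common to all these results, that $X$ is projective. Let $v$ be primitive with $v^2=2n>0$, and let $\sigma$ be generic and, on a K3 surface, in the distinguished component. Our main result, Theorem \ref{t:main}, says that \emph{$M_\sigma(v)$ exists and is a non-empty, connected, compact K\"ahler manifold with a holomorphic symplectic form. It is a deformation of $\Hilb^nX\times\hat X$ or of $\Hilb^{n+1}X$, and it is projective if and only if $X$ is.} We also show that the Bayer--Macr\`i classes are K\"ahler (Theorem \ref{t:class}). For a K3 surface it follows that the spaces $M_\sigma(v)$ are precisely the hyperk\"ahler manifolds in one bimeromorphic class (Corollary \ref{c:models}), as in the projective case \cite{BM14b}.

The closest earlier work on non-algebraic surfaces concerns sheaves. Perego and Toma \cite{PT17} constructed compact moduli spaces of slope stable sheaves on any K3 surface when the rank is prime to $c_1$. These were known to be K\"ahler when all the sheaves are locally free. Perego \cite{Per19} conjectured that they always are, and Liu and Shen \cite{LS26} proved this by studying limits of hyperk\"ahler manifolds. These spaces occupy particular chambers in our picture (see section 5), and we do not use the theorem of Liu and Shen. Stability conditions on K3 surfaces with trivial Picard group were classified in \cite{HMS08}.

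As in \cite{MM11,MYY14,BM14a}, we use a Fourier--Mukai transform to turn stable complexes into sheaves. Geometric invariant theory is then unavailable, and we replace it by gauge theory. When $\NS(X)\neq0$ we find a twisted partner on which \emph{every} stable object of class $v$ becomes a slope stable vector bundle. The moduli space is then a space of instantons with no bubbling, and so is compact and hyperk\"ahler. When $\NS(X)=0$ there are too few partners. In that case we borrow an idea from \cite{KLV14}: by Verbitsky's application of Ratner theory, $X$ is an arbitrarily small deformation of a fixed projective surface.

We do not treat the singular spaces which arise on walls or for imprimitive $v$, nor K\"ahler surfaces with non-trivial canonical bundle.

\section*{Notation}
\begin{tabbing}
$a$, $b$, $e$, \ldots\qquad\= objects of $D(X)$, with cohomology sheaves $A^i$, $B^i$, $E^i$, \ldots\\
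surface\> a complex 2-torus or a K3 surface\\
$D(X)$\> bounded complexes of $\OO_X$-modules with coherent cohomology\\
$\tH(X)$\> $H^{\mathrm{ev}}(X,\R)$, with $\langle(r,c,a),(r',c',a')\rangle=cc'-ra'-r'a$\\
$\tH^{1,1}$\> the real subspace $H^0\oplus H^{1,1}\oplus H^4$, of signature $(2,h^{1,1})$\\
$N=N(X)$\> the lattice $\Z\oplus\NS(X)\oplus\Z$, which may be degenerate\\
$v(e)$\> the Mukai vector, or class, $\ch(e)\sqrt{\mathrm{td}_X}$\\
$\varrho$\> the class $(0,0,1)$ of a skyscraper sheaf\\
root\> an element of $N$ of square $-2$\\
$\hat X$, $\Hilb^nX$\> the dual torus and the Douady space of $n$ points
\end{tabbing}

A \emph{twisted surface} $(Y,\alpha)$ is a surface with a \v Cech 2-cocycle $\alpha$, valued in a finite group of roots of unity, for which there is a non-zero $\alpha$-twisted vector bundle $G$. Since $\alpha$ is locally constant, twisted bundles have connections and Chern--Weil forms. For a twisted complex we put $\ch(e)=\ch(e\otimes G^\vee)/\ch(G^\vee)$, so that $v(e)\in N(Y)_\Q$.

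A \emph{Fourier--Mukai transform} $\Phi:D(Y,\alpha)\to D(X)$ is a functor given by a perfect kernel whose adjoint kernel is its inverse under convolution. It acts on families over any complex space, compatibly with base change. By Riemann--Roch it induces a rational Hodge isometry $\tH(Y)\to\tH(X)$. A surface is projective exactly when $N$ contains a positive definite plane, so $Y$ is projective if and only if $X$ is.

Let $\EE$ be a family of objects of class $v$ over a compact K\"ahler manifold $M$, possibly twisted in the above sense by a cocycle from $M$. Let $v_1(\EE)$ be the component of $\ch(\EE)\sqrt{\mathrm{td}_X}$ in $\tH(X)\otimes H^2(M,\R)$. Mukai's homomorphism is
\[\lambda:v^\perp\to H^2(M,\R),\qquad \lambda(x)=\langle x,v_1(\EE)\rangle.\]
It respects Hodge structures, is unchanged on tensoring $\EE$ with a line bundle from $M$, and is compatible with Fourier--Mukai transforms.

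\section{Stability Conditions on Non-algebraic Surfaces}
In this section and the next, $X$ is not projective. A stability condition $\sigma=(Z,\PP)$ will always have a central charge $Z:N\to\C$ with the support property: there is a constant $C$ such that $\|v(e)\|\leq C|Z(e)|$ for all semistable $e$. For $u\in N$ with $Z(u)\neq0$ we put
\[\theta_\sigma=\Im\bigl(Z/Z(u)\bigr),\qquad \HH_\sigma(u)=\{x\in N:\theta_\sigma(x)=0\}.\]
We use the following formal consequences of the support property (see \cite[Theorem 7.1]{Bri07}, \cite[\S9]{Bri08} and \cite[Proposition 3.3]{BM11}).
\begin{enumerate}
\item[(S1)] The categories $\PP(\phi)$ have finite length. The map $\sigma\mapsto Z$ is a local homeomorphism, with a local inverse on a ball whose radius depends only on $C$.
\item[(S2)] Suppose $Z_0(u)\neq0$ has phase $\phi$. For $\sigma$ near $\sigma_0=(Z_0,\PP_0)$, the $\sigma$-stable objects of class $u$ and phase near $\phi$ are the objects of class $u$ in $\PP_0(\phi)$ which are \emph{$\theta_\sigma$-stable}. This means that $\theta_\sigma<0$ on their proper non-zero subobjects. The same holds for semistability with $\leq$. Only finitely many classes of subobjects occur.
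\end{enumerate}
We call $\sigma$ \emph{generic} for $u$ if $Z(u)\neq0$ and all semistable objects of class $u$ are stable. By (S2) this is an open condition, and the stable objects do not change near such a $\sigma$. It holds whenever $\HH_\sigma(u)=\Z u$.

\begin{lemma}\label{l:ns}
Let $Y$ be a non-projective surface. Then $\NS(Y)_\Q$ is negative semi-definite, and its radical is zero or spanned by the class $f$ of a curve. Any real linear form on $\NS(Y)$ which is positive on all curves is given by a K\"ahler class.
\end{lemma}
\begin{proof}
A class of positive square would make $Y$ projective, and the radical has rank at most one by the Hodge index theorem. An isotropic class is effective up to sign, by Riemann--Roch on a K3 surface and by the Appell--Humbert theorem on a torus. Represent the linear form by a real $(1,1)$-class. If the radical is non-zero, add a large multiple of $f$. Otherwise add a large multiple of a class in the positive cone orthogonal to $\NS(Y)$. The result lies in the positive cone and is positive on curves, so it is K\"ahler \cite{Buc99}.
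\end{proof}

We shall need Mukai's inequality in the form \cite[Lemma 2.7]{HMS08}. If $a\to e\to b$ is a triangle with $\Ext^{\leq0}(a,b)=0=\Ext^{<0}(b,b)$, then
\begin{equation}\label{e:mukai}
\ext^1(a,a)+\ext^1(b,b)\leq\ext^1(e,e).
\end{equation}

\begin{lemma}\label{l:rigid}
On a torus, $\ext^1(e,e)\geq2$ for every non-zero object $e$.
\end{lemma}
\begin{proof}
Taking for $b$ the top cohomology of $e$ in \eqref{e:mukai}, we reduce to a sheaf $E$. Now $\ext^1(E,E)=v(E)^2+2\hom(E,E)$ is even. If it vanishes, $E$ is isomorphic to its small translates and so has positive rank. But then $H^1(\OO_X)\neq0$ is a summand of $\Ext^1(E,E)$.
\end{proof}

So the class $u$ of a stable object satisfies $u^2\geq-2$ on a K3 surface and $u^2\geq0$ on a torus. Non-zero classes satisfying this inequality will be called \emph{admissible}.

Given a K\"ahler class $\omega$ and $b\in\R$, let $\mu_\omega=\omega c_1/\rk$. Let $\A_{\omega,b}$ consist of the complexes $e$ in degrees $-1$ and $0$ such that $E^{-1}$ is torsion-free with all non-zero subsheaves of slope $\leq b$, and all non-zero torsion-free quotients of $E^0$ have slope $>b$. The next two propositions adapt arguments of Bridgeland \cite{Bri08}.

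\begin{prop}\label{p:geom}
Let $(Y,\alpha)$ be a non-projective twisted surface. Let $\sigma$ be a stability condition on it for which every $\OO_y$ is stable of phase $1$. Then
\[\Im Z(r,c,a)=\omega c-br\]
for some K\"ahler class $\omega$ and some $b\in\R$. For any such $\omega$ the heart $\PP(0,1]$ is $\A_{\omega,b}$. The stable objects of phase $1$ are the $\OO_y$ and the shifts $E[1]$ of $\mu_\omega$-stable bundles of slope $b$.
\end{prop}
\begin{proof}
Let $e$ be a stable object of the heart, other than a skyscraper. By stability and Serre duality, $\Hom(e,\OO_y[i])=0$ for $i\neq0,1$, and also for $i=0$ if $e$ has phase $1$. So $e$ is locally a complex of free modules in degrees $-1$ and $0$, and is a shifted bundle if it has phase $1$. Hence the heart is the tilt of $\coh(Y,\alpha)$ at a torsion pair $(T,F)$ in which $F$ consists of torsion-free sheaves. Moreover a sheaf in $\PP(1)$ has finite support. Thus $\Im Z>0$ on all sheaves in $T$ with infinite support, and in particular on sheaves of dimension one. Lemma \ref{l:ns} now provides $\omega$. As $T$ is closed under quotients and $F$ under subsheaves, the sign of $\Im Z$ shows that $T$ and $F$ lie in the two classes defining $\A_{\omega,b}$. There are no non-zero maps from the first class to the second, so equality holds.

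If $E[1]$ is stable of phase $1$ then $E$ is $\mu_\omega$-stable, since a saturated subsheaf of slope $b$ gives a subobject. Conversely let $E$ be a $\mu_\omega$-stable bundle of slope $b$. Since $\Ext^1(\OO_y,E)=0$, a simple subobject of $E[1]$ in $\PP(1)$ is the shift of a stable bundle of slope $b$. A non-zero map between such bundles is an isomorphism.
\end{proof}

The vectors $\Omega\in\tH^{1,1}\otimes\C$ whose real and imaginary parts span a positive definite plane form two components, exchanged by conjugation. Let $\Pi^+$ be the one containing $e^{i\omega}$ for K\"ahler $\omega$. Let $\Pi_0^+\subset\Pi^+$ consist of the vectors orthogonal to no admissible class. We write $Z_\Omega$ for the restriction of $\langle\Omega,-\rangle$ to $N$.

\begin{prop}\label{p:exist}
\rule{0pt}{0pt}
\begin{enumerate}
\item The set $\Pi_0^+$ is open and connected. If $\Omega_t$ is a path in it and $Z_{\Omega_0}$ is the central charge of $\sigma$, then $Z_{\Omega_t}$ lifts to a path of stability conditions starting at $\sigma$.
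\item For $\beta\in H^{1,1}(X,\R)$ and $\omega$ K\"ahler with $\omega^2>4$, the charge $Z_{\exp(\beta+i\omega)}$ and the heart $\A_{\omega,\beta\omega}$ define a stability condition $\sigma_{\beta,\omega}$ for which every $\OO_x$ is stable of phase $1$. These lie in one connected component.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The orthogonal complement of $\Omega$ in $\tH^{1,1}$ is negative definite. Hence, locally uniformly on $\Pi^+$, there are constants $C_1,C_2>0$ with
\[\|u\|^2\leq C_1|Z_\Omega(u)|^2-C_2u^2.\]
So locally only finitely many admissible classes have $|Z_\Omega(u)|\leq1$. Therefore $\Pi_0^+$ is the complement of a locally finite union of complex hyperplanes. On its compact subsets we have $\|u\|\leq C|Z_\Omega(u)|$ for all admissible $u$, with a uniform $C$. Now apply (S1).

(2) Suppose $u=(r,c,a)$ is admissible and $Z(u)$ is real. If $r\neq0$, the Hodge index theorem gives
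\[2rZ(u)=u^2+r^2\omega^2-(c-r\beta)^2>4r^2-2.\]
If $r=0$ then $\omega c=0$, which forces $c=0$ because a $(-2)$-class on a K3 surface is effective up to sign. In either case $|Z(u)|\geq1$. So $e^{\beta+i\omega}\in\Pi_0^+$. Also $Z\geq1$ on stable bundles of slope $\beta\omega$, and hence on all $\mu_\omega$-semistable sheaves of that slope. Thus $Z$ is a stability function on the tilt $\A_{\omega,\beta\omega}$.

First take $\beta=0$ and $\omega$ rational on $\NS(X)$, so that $\Im Z$ is discrete. We check that the heart is noetherian. Let $k_1\subset k_2\subset\cdots\subset e$. Dividing by some $k_i$, we may assume that $\Im Z(k_i)=0$. The subsheaves $K_i^{-1}\subset E^{-1}$ stabilize, so after dividing again we may assume that the $k_i$ are sheaves of finite length. With $q_i=e/k_i$ we have an exact sequence
\[0\to E^{-1}\to Q_i^{-1}\to k_i\to E^0,\]
in which $Q_i^{-1}$ is torsion-free and so lies in $(E^{-1})^{\vee\vee}$. This bounds the length of $k_i$. As the heart is noetherian and $\Im Z$ is discrete, Harder--Narasimhan filtrations exist \cite[Proposition B.2]{BM11}. Jordan--H\"older filtrations exist since $|Z|$ is bounded below on the non-zero objects of each $\PP(\phi)$. The estimate in (1) gives the support property.

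Now lift a path from this pair to any other $(\beta,\omega)$. Since $Z(\OO_x)=-1$, the bound $|Z(u)|\geq1$ shows that $\OO_x$ is never strictly semistable. So it is stable all along the path, and Proposition \ref{p:geom} identifies the endpoint with $\sigma_{\beta,\omega}$.
\end{proof}

For a K3 surface we let $\Stab^\dagger(X)$ be the component just found. For a torus we let $\Stab^\dagger(X)$ be the space of \emph{all} stability conditions.

\section{Identifying the Stable Objects with Instantons}
We start from the following theorem of Mukai, O'Grady and Yoshioka (see \cite{Muk87} and \cite[Theorems 0.1 and 8.1]{Yos01}).

\begin{thm}\label{t:yos}
Let $Y$ be a projective surface, $u\in N(Y)$ a primitive class of positive rank with $u^2=2n\geq0$, and $H$ a generic polarization. Then the Gieseker moduli space $M_H(u)$ is a non-empty connected projective symplectic manifold. If $n=0$ it is a surface of the same kind as $Y$. If $n>0$ it is deformation equivalent to $\Hilb^nY\times\hat Y$ for a torus and to $\Hilb^{n+1}Y$ for a K3 surface. In the last case $\lambda$ is an isometry from the integral part of $u^\perp$ onto $H^2(M_H(u),\Z)$.
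\end{thm}

\begin{prop}\label{p:inst}
Let $(Y,\alpha)$ be a twisted surface and $\omega$ a K\"ahler class. Let $u=(r,c,a)$ be the class of an object, with $r>0$ and $u^2\geq0$. Assume that
\begin{itemize}
\item[$(*)$] if $E$ is a $\mu_\omega$-polystable twisted bundle of class $u+j\varrho$ for an integer $j\geq0$, then $j=0$ and $E$ is $\mu_\omega$-stable.
\end{itemize}
Then the moduli space $M$ of $\mu_\omega$-stable twisted bundles of class $u$ is a compact hyperk\"ahler manifold, and $-\lambda(0,\omega,\omega c/r)$ is a K\"ahler class on it. Moreover $M$ deforms to one of the spaces of Theorem \ref{t:yos}, for a projective deformation of $Y$. Under this deformation the universal bundles correspond topologically, up to twisted line bundles from the two factors.
\end{prop}
\begin{proof}
Twisted bundles on $Y$ correspond to bundles on $\mathbb P(G)$ which are sums of copies of $\OO(1)$ on the fibres. So the simple ones have an analytic moduli space with local universal families \cite{KO89}.

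Take $r$th roots of the transition functions of the determinant of an object of class $u$. Tensoring with the inverse of the resulting twisted line bundle, we may assume that $c=0$ and that $\alpha$ has values in $\mu_r$. Since $H^3(Y,\Z)$ is torsion-free, the classes $\xi\in H^2(Y,\Z)$ whose smooth line bundle has an $\alpha^{-1}$-twisted $r$th root $R_\xi$ form a coset of $rH^2(Y,\Z)$. Tensoring with $R_\xi$ turns twisted bundles into ordinary smooth bundles. Every twisted sheaf $F$ has a finite resolution by twisted bundles, because $G^\vee\otimes F$ is a quotient of a bundle \cite{Sch82}. Hence $ue^{\xi/r}$ is integral.

Let $B$ be a small ball about $b_0=(Y,\omega)$ in the manifold of pairs consisting of a fibre of the Kuranishi family and a K\"ahler class on it. Yau's theorem gives hyperk\"ahler metrics $g_b$ on the underlying smooth manifold, depending smoothly on $b\in B$. An \emph{instanton} will mean an $\alpha$-twisted Hermitian bundle with an anti-self-dual unitary connection. Let $M_b$ be the space of $g_b$-instantons of class $u$. By the twisted Kobayashi--Hitchin correspondence \cite{Per21}, instantons with $c_1=0$ correspond to polystable bundles with $c_1=0$, and irreducible ones to stable bundles. In particular $M_{b_0}=M$. Once a connection on $R_\xi$ is fixed, instantons become ordinary $U(r)$-connections with prescribed scalar self-dual curvature, so the usual analysis \cite{DK90} applies.

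\claim{1}{After shrinking $B$, condition $(*)$ holds for all $b\in B$, and the $M_b$ form a smooth proper family of hyperk\"ahler manifolds.}
Consider $g_{b_k}$-instantons of classes $u+j_k\varrho$, with $j_k\geq0$ and $b_k\to b$. Their energies are bounded and non-negative, so we may assume $j_k$ is constant. By Uhlenbeck's theorems a subsequence converges modulo gauge, away from a finite set, to a $g_b$-instanton of class $u+j\varrho$ with $j\geq j_k$. The convergence is smooth everywhere if $j=j_k$. If $(*)$ holds at $b$, then $j=j_k=0$ and the limit is irreducible, so almost all terms of the subsequence are irreducible. This shows that $(*)$ is open and that the family is proper where it holds.

On a hyperk\"ahler surface the self-dual forms have a parallel frame. So the obstruction space of an instanton is three copies of its space of infinitesimal automorphisms, and its trace-free part vanishes at an irreducible connection. The trace of the equation says that the determinant is flat, and the flat connections form a torus independent of $b$. Hence the family is a submersion over $B$. The $L^2$-metric on $M_b$ is hyperk\"ahler \cite{Ito87}. Its K\"ahler class on $M$ is a positive multiple of the fibre integral of $-\ch_2(\EE)\,\omega$ (see \cite{DK90,ST92}), which is $-\lambda(0,\omega,0)$.

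\claim{2}{Some $M_b$ is one of the spaces of Theorem \ref{t:yos}.}
Choose $\xi_k$ in our coset with $\xi_k/k\to\omega$, and project the period plane of $Y$ to $\xi_k^\perp$. By local Torelli this gives small deformations $Y_k\to Y$ on which $\xi_k$ has type $(1,1)$. For large $k$ it is K\"ahler, so $Y_k$ is projective and $R_{\xi_k}$ can be taken holomorphic. Write $u'=ue^{\xi_k/r}=mu_0$ with $u_0$ primitive. Choose $b\in B$ over $Y_k$ whose K\"ahler class is proportional to a generic polarization $H$. Then $M_b$ is the space of $\mu_H$-stable bundles of class $u'$.

Let $E$ be a Gieseker semistable sheaf of class $u'$. The double dual of its graded object for slope stability is a polystable bundle of class $u'+j\varrho$ with $j\geq0$. So $(*)$ shows that $E$ is a $\mu_H$-stable bundle. Applying this to $E_0^{\oplus m}$ with $E_0\in M_H(u_0)$ gives $m=1$. Hence $M_b=M_H(u')$.

The last assertion holds because the universal projective bundle is defined over the whole family.
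\end{proof}

Let $w\in N$ be primitive and isotropic. We say that a Fourier--Mukai transform $\Phi:D(Y,\alpha)\to D(X)$ is \emph{adapted} to $(\sigma,w)$ if the objects $\Phi(\OO_y)$ are all $\sigma$-stable, of class $w$ and of the same phase.

\begin{prop}\label{p:align}
Let $\Phi$ be adapted to $(\sigma,w)$. Suppose $u\in N$ satisfies $u^2\geq0$, $\langle u,w\rangle\neq0$ and $Z(u)\in\R Z(w)$, and that $\sigma$ is generic for $u$. Then $M_\sigma(u)$ exists, and $\Phi$ identifies it, up to shift, with a moduli space of stable bundles satisfying the hypotheses of Proposition \ref{p:inst}.
\end{prop}
\begin{proof}
Transport $\sigma$ to $(Y,\alpha)$ and rotate it so that the points have phase $1$. Take $\omega$ and $b$ as in Proposition \ref{p:geom}. Changing the sign of $u$ if necessary, $u'=-\Phi^{-1}(u)$ has rank $\langle u,w\rangle>0$ and slope $b$. If $E$ is a polystable bundle of class $u'+j\varrho$, then $E[1]\oplus\OO_y^{\oplus j}$ is semistable of class $-u'$. By genericity it is stable, which is $(*)$. By Proposition \ref{p:geom} the stable objects of class $-u'$ and phase $1$ are the shifts of stable bundles of class $u'$. Finally, a perfect complex whose derived fibres are bundles is itself a bundle, so the two moduli functors agree.
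\end{proof}

It remains to find enough adapted transforms.

\begin{lemma}\label{l:noroot}
Let $w$ be primitive and isotropic with $Z(w)\neq0$. If $\HH_\sigma(w)$ is non-degenerate of rank two and contains no root, then $\sigma$ is generic for $w$.
\end{lemma}
\begin{proof}
Let $u_i$ be the classes of the stable factors of a semistable object of class $w$. Non-isomorphic stable objects of the same phase pair non-negatively, and no $u_i$ is a root. So $\langle u_i,u_j\rangle\geq0$ for all $i,j$. As $w^2=0$, each $u_i$ is orthogonal to $w$, and so is a positive multiple of $w$. Hence there is only one factor.
\end{proof}

\begin{prop}\label{p:partner}
Let $w=(r,c,a)$ be primitive and isotropic with $r>0$, and suppose the plane spanned by $w$ and $\varrho$ contains no root. Then some $\sigma_{\beta,\omega}$ is generic for $w$ and has an adapted transform.
\end{prop}
\begin{proof}
Take $\beta=c/r$, and take $\omega$ orthogonal to no non-zero element of $\NS(X)$. Then $Z(w)=r\omega^2/2$, and the classes with real charge are exactly those in the given plane. By Lemma \ref{l:noroot}, $\sigma_{\beta,\omega}$ is generic for $w$. Apply Proposition \ref{p:align} to the identity, which is adapted to $\varrho$. We find that the stable objects of class $w$ are the $\mu_\omega$-stable bundles, and that they form a surface $Y$ of the same kind as $X$. Trivializing their determinants at a point of $X$ gives a universal bundle $\EE$ twisted by a $\mu_r$-valued cocycle $\alpha^{-1}$ from $Y$. It defines $\Phi:D(Y,\alpha)\to D(X)$.

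We check that $\Phi$ is an equivalence by Mukai's argument \cite{Muk87}. The relative $\rhom$ between the two pull-backs of $\EE$ to $X\times Y\times Y$ is locally on $Y\times Y$ a complex of free modules in degrees $0,1,2$. It is exact off the diagonal, which has codimension two, so its only cohomology is in degree $2$. By base change this sheaf is locally $\OO_T$ for a subspace $T$ supported on the diagonal. By relative duality the two families are locally isomorphic over $T$, so $T$ is the diagonal itself. Thus the kernel of the composite of $\Phi$ with its right adjoint is a line bundle on the diagonal. The unit of the adjunction is non-zero on each $\OO_y$, so it is an isomorphism and $\Phi$ is fully faithful. The left and right orthogonals of its image agree by Serre duality. As $D(X)$ is indecomposable, they vanish. The counit is then an isomorphism of kernels, because it is one on each $\OO_x$.
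\end{proof}

To move adapted transforms across walls we use spherical twists, as in \cite[\S12]{Bri08} and \cite[\S6]{BM14b}. The following argument is the one for reflection functors (compare \cite{SY13}), and needs no moduli spaces.

\begin{lemma}\label{l:reflect}
Let $s$ be a simple spherical object of $\PP=\PP(\phi)$, with twist $T_s$, and let $\tau$ be the reflection in $v(s)$. Let $\theta$ be a real linear form on $N$, and let $e\in\PP$ be $\theta$-stable with $\theta(e)=0$. If $\theta(s)<0$ then $T_se$ lies in $\PP$ and is $\theta\tau$-stable. If $\theta(s)>0$ the same holds for $T_s^{-1}e$.
\end{lemma}
\begin{proof}
The two cases are dual, so let $\theta(s)<0$. Then $\Hom(e,s)=0$, so $\Ext^2(s,e)=0$. Hence $T_se$ lies in $\PP$, in an exact sequence
\[0\to\Hom(s,e)\otimes s\to e\to T_se\to\Ext^1(s,e)\otimes s\to0.\]
Since $T_s^{-1}s=s[1]$, we have $\Hom(s,T_se)=0$. Dually, $T_s^{-1}b\in\PP$ whenever $b\in\PP$ and $\Hom(s,b)=0$. As $\Ext^1(s,s)=0$, it follows that for any $q\in\PP$ the object $T_s^{-1}q$ is an extension of an object of $\PP$ by some $s^{\oplus m}[1]$.

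Let $b\subset T_se$ be a proper non-zero subobject, with quotient $q$. Then $a=T_s^{-1}b$ lies in $\PP$. The induced map $g:a\to e$ is neither zero nor an isomorphism. Its cone is $T_s^{-1}q$, so its kernel is $s^{\oplus m}$. Therefore $\theta\tau(b)=\theta(a)=m\theta(s)+\theta(\operatorname{im}g)<0$.
\end{proof}

\begin{prop}\label{p:cross}
Let $\sigma,\sigma'\in\Stab^\dagger(X)$ be generic for $w$, and let $\Phi$ be adapted to $(\sigma,w)$. Then $T\Phi$ is adapted to $(\sigma',w)$ for some product $T$ of spherical twists and their inverses. On a torus, $T$ is the identity.
\end{prop}
\begin{proof}
Put $e_y=\Phi(\OO_y)$, so that $\ext^1(e_y,e_y)=2$. On a torus we argue as in \cite[\S2]{HMS08}. By \eqref{e:mukai} and Lemma \ref{l:rigid}, $e_y$ is $\sigma'$-semistable and all its stable factors are isomorphic. As $w$ is primitive, $e_y$ is stable. Choose a $\sigma'$-stable object $a$ such that $\Phi^{-1}(a)$ has non-zero rank. After a shift, $\Hom(a,e_y)\neq0$ for general $y$, and hence for all $y$. By Serre duality the phases of the $e_y$ lie in an open interval of length $2$, so they are equal.

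On a K3 surface, join $\sigma$ to $\sigma'$ by a general path with $Z(w)\neq0$. By (S2) it suffices to cross a point $\sigma_0$ at which $\HH=\HH_{\sigma_0}(w)$ has rank two. There the $e_y$ are $\theta$-stable objects of $\PP=\PP_0(\phi)$, where $\theta|_\HH$ has kernel $\Z w$. We need $T$ such that the $Te_y$ are $(-\theta)$-stable objects of $\PP$ of class $w$. If all $e_y$ are simple there is nothing to do.

\claim{1}{A non-simple indecomposable object of $\PP$ of primitive isotropic class $w'$ has a spherical simple factor $s$ with $\langle v(s),w'\rangle\leq0$.}
By primitivity there are at least two non-isomorphic simple factors. Non-isomorphic factors pair non-negatively. By indecomposability each pairs positively with some other. So a factor of non-negative square pairs positively with $w'$. Since $w'^2=0$, not all factors can do so.

\smallskip
Take such a factor $s$ of a non-simple $e_y$. Then $\theta(s)\neq0$. Let $R=T_s^{\pm1}$ be the twist given by Lemma \ref{l:reflect}. If $\langle v(s),w\rangle=0$, then $\tau w=w$ and $\theta\tau=-\theta$ on $\HH$, so $T=R$ works.

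Otherwise $\HH$ is indefinite and represents zero, so its only roots are $\pm v(s)$. Indeed, a product of two reflections in roots has rational unit eigenvalues, and so is $\pm1$. The sign $-1$ would give two orthogonal roots, which is impossible. Now $\langle v(s),\tau w\rangle>0$, so Claim 1 shows that every $Re_y$ is simple. In particular it is $(-\theta\tau)$-stable. Since $-\theta\tau(s)=\theta(s)$, a second application of Lemma \ref{l:reflect} shows that $T=R^2$ works.
\end{proof}

\begin{prop}\label{p:dense}
Suppose $\NS(X)\neq0$. Let $v^2>0$, and let $\sigma\in\Stab^\dagger(X)$ have $Z(v)\neq0$. Then arbitrarily close to $\sigma$ there is a $\sigma'=(Z',\PP')$ with a transform adapted to some $(\sigma',w)$, where $\langle v,w\rangle\neq0$ and $Z'(v)\in\R Z'(w)$.
\end{prop}
\begin{proof}
Normalize so that $Z(v)=-1$. If $\NS(X)$ has a radical, perturb so that $\Im Z(f)\neq0$. Let $K\subset N_\R$ be the kernel of $\Im Z$.

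\claim{1}{$K$ contains a vector $e^\gamma$, with $\gamma\in\NS(X)_\R$ and $\langle v,e^\gamma\rangle\neq0$.}
By Lemma \ref{l:ns}, $N$ has only one positive direction, so $K\cap v^\perp$ is negative definite. It is non-zero because $\rk N\geq3$. So $K$ contains two isotropic vectors which pair non-trivially with $v$ and with each other. Isotropic vectors of rank zero are mutually orthogonal, again by Lemma \ref{l:ns}. Hence one of the two is a multiple of some $e^\gamma$.

\claim{2}{The classes $\gamma'\in\NS(X)_\Q$ for which the span of $e^{\gamma'}$ and $\varrho$ contains no root are dense.}
Choose $D_0\in\NS(X)$ not divisible by $5$. Doubling it if necessary, we have $D_0^2\not\equiv-2\pmod5$. The classes $\gamma'=D/5^k$, with $k\geq1$ and $D\equiv D_0\pmod 5$, are dense. A root in the corresponding plane has the form $(5^km,mD,a)$ with $m,a\in\Z$ and $m(mD^2/2-5^ka)=-1$. Then $m=\pm1$ and $D^2\equiv-2\pmod5$, a contradiction.

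\smallskip
Choose distinct $\gamma_k\to\gamma$ as in Claim 2, and let $w_k$ be the primitive positive multiple of $e^{\gamma_k}$. The planes $P_k$ spanned by $v$ and $w_k$ converge to an indefinite plane in $K$.

\claim{3}{Only finitely many $P_k$ contain a root.}
Let $s\in P_k$ be a root. As $P_k$ has a rational isotropic vector, $\langle v,s\rangle^2+2v^2$ is a perfect square. This bounds $\langle v,s\rangle$. So the projection of $s$ to $v^\perp$ has bounded square. It lies on the line $P_k\cap v^\perp$, and these lines converge to a negative definite one. Hence only finitely many $s$ occur. Each determines the plane, and a plane contains at most two of the $w_k$.

\smallskip
Now choose $Z_k\to Z$ such that $Z_k(w_k)\neq0$ and such that the elements of $N$ with real charge are exactly those in $P_k$. For large $k$, the stability condition $\sigma'$ near $\sigma$ with charge $Z_k$ is generic for $w_k$ by Lemma \ref{l:noroot}. It has an adapted transform by Propositions \ref{p:partner} and \ref{p:cross}.
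\end{proof}

\section{K\"ahlerness of the Moduli Spaces}
For projective $X$ we let $\Stab^\dagger(X)$ be Bridgeland's component \cite{Bri08}. For an abelian surface this is again the whole space \cite[Theorem 1]{HMS08}.

\begin{thm}\label{t:main}
Let $X$ be any complex 2-torus or K3 surface. Let $v\in N(X)$ be primitive with $v^2=2n>0$, and let $\sigma\in\Stab^\dagger(X)$ be generic for $v$.
\begin{enumerate}
\item The moduli space $M_\sigma(v)$ exists. It is a non-empty connected compact K\"ahler manifold of dimension $2n+2$ with a holomorphic symplectic form.
\item For a torus it is deformation equivalent to $\Hilb^nX\times\hat X$. For a K3 surface it is deformation equivalent to $\Hilb^{n+1}X$, and $\lambda$ is a Hodge isometry from the integral part of $v^\perp$ onto $H^2(M_\sigma(v),\Z)$.
\item It is projective if and only if $X$ is projective.
\end{enumerate}
\end{thm}

The projective case is known \cite{MYY14,Yos16,BM14a}, so from now on $X$ is not projective. The results of section 2 will settle the case $\NS(X)\neq0$. For the remaining case we need the following.

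\begin{prop}\label{p:ergodic}
Suppose $\NS(X)=0$ and $v=(r,0,-k)$, with $r,k>0$ coprime. Then there is a projective surface $X_0$, with Kuranishi family $\mathcal X\to B$, and a smooth proper family $\mathcal M\to B$ of K\"ahler manifolds with the following properties. The fibre $M_0$ is $M_H(v)$ for a generic $H$, and its universal sheaf extends over $\mathcal M$. There are $t$ arbitrarily close to $0$ such that $X_t\cong X$ and $M_t$ is the moduli space of Gieseker stable sheaves of class $v$ on $X_t$.
\end{prop}

Before the proof we recall Verbitsky's theorem (\cite[Theorem 2.5]{Ver17}; see also \cite{BL21}). Let $\Gamma$ have finite index in the isometry group of a lattice of signature $(3,b)$ with $b\geq2$, and let $p$ be an oriented positive definite plane. Then either $p$ is rational, or $\Gamma p$ is dense, or the closure of $\Gamma p$ contains all positive planes through some rational vector of $p$. In every case the closure contains a rational plane.

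\begin{proof}
Apply this to the period plane of $X$. For a K3 surface take $\Gamma=O(H^2(X,\Z))$, and for a torus take the image of $SL(H^1(X,\Z))$. Surfaces whose periods lie in one orbit are isomorphic, by the Torelli theorem in the first case and by linear algebra in the second. A surface $X_0$ with rational period plane is projective. So by local Torelli there are $t_i\to0$ in its Kuranishi space with $X_{t_i}\cong X$. Put $M_0=M_H(v)$.

\claim{1}{After shrinking $B$, a neighbourhood $\mathcal M$ of $M_0$ in the relative moduli space of simple sheaves \cite{KO89} is smooth and proper over $B$ and carries a universal sheaf $\EE$.}
For simple $E$ the trace $\Ext^2(E,E)\to H^2(\OO)$ is an isomorphism. It takes the obstruction to deforming $E$ with the surface to the obstruction for $\det E$ (see \cite{BF03,PT17}). The latter vanishes, as $\Pic^0(\mathcal X/B)$ is smooth over $B$. So the relative moduli space is smooth over $B$ near $M_0$, which is open and compact in the central fibre.

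Distinct points of $M_0$ have no non-zero maps between them. By semicontinuity they have disjoint neighbourhoods. By compactness $M_0$ has a Hausdorff neighbourhood, consisting of torsion-free sheaves, whose central fibre is $M_0$. After shrinking it is proper over $B$, and its fibres are K\"ahler by the Kodaira--Spencer theorem.

Scalars act with weight $\chi=\chi(E)$ on the determinant of cohomology, and with weight $r$ on $\det E$ along a section of $\mathcal X\to B$. These weights are coprime, so the local universal sheaves can be glued.

\claim{2}{For large $i$, all sheaves in $M_{t_i}$ are Gieseker stable.}
Otherwise we may pass to a subsequence and find $E_i\in M_{t_i}$ converging to $E_0\in M_0$, with torsion-free quotients $Q_i$ of a fixed rank $0<q<r$ and $\chi(Q_i)/q\leq\chi/r$. As $\NS(X)=0$, the line bundle $L_i=\det Q_i$ lies in $\Pic^0$. There is a natural non-zero map $\bigwedge^qE_i\to L_i$, and $Q_i$ is the image of the induced map
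\begin{equation}\label{e:plucker}
E_i\to\mathcal Hom\bigl(\textstyle\bigwedge^{q-1}E_i,L_i\bigr).
\end{equation}
The maps $\bigwedge^qE\to L$ form a linear fibre space over $\mathcal M\times_B\Pic^0(\mathcal X/B)$ \cite{Fle81}. Its projectivization is proper over $B$, so we may assume that our points $h_i$ in it converge to some $h_0$.

Choose a minimal analytic germ $W$ at $h_0$ which contains infinitely many $h_i$. It is irreducible, and we take a small irreducible representative. Let $\mathcal Q$ be the image of the universal version of \eqref{e:plucker} over $W$. By generic flatness \cite{Fri67}, outside a nowhere dense analytic subset $W'$ the sheaf $\mathcal Q$ is flat over $W$ and its formation commutes with passing to fibres. By minimality $W\setminus W'$ contains some $h_i$. It is connected, so all fibres of $\mathcal Q$ over it have the Chern character of this $Q_i$.

Pull $\mathcal Q$ back to a disc through $h_0$ whose other points avoid $W'$, and divide by the torsion supported over the centre. The central fibre is then a quotient $Q$ of $E_0$ of rank $q$, with $c_1(Q)=0$ and $\chi(Q)/q\leq\chi/r$. This contradicts the stability of $E_0$.

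\claim{3}{For such $i$, every Gieseker stable sheaf $F$ of class $v$ on $X_{t_i}$ lies in $M_{t_i}$.}
We use Mukai's method (compare \cite{KLS06}). If $F$ is missing, then $\Hom(F,E)=\Ext^2(F,E)=0$ for all $E\in M_{t_i}$. So the relative $\rhom(F,\EE)[1]$ is a bundle of rank $v^2$ on $M_{t_i}$, and its Chern class $c_{v^2+2}$ vanishes. By Riemann--Roch this number depends only on $v$ and $\ch(\EE)$, so we can compute it on $M_0$. There it is $1$: by \cite[Theorem 1]{Mar02}, the corresponding class on $M_0\times M_0$ is the class of the diagonal.

\smallskip
So the stable sheaves form the open subset $M_{t_i}$ of the moduli space of simple sheaves on $X_{t_i}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose $\NS(X)\neq0$. Small changes of $\sigma$ do not affect the moduli functor. So Propositions \ref{p:dense} and \ref{p:align} identify $M_\sigma(v)$ with a moduli space of stable twisted bundles to which Proposition \ref{p:inst} applies.

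Suppose $\NS(X)=0$. Perturb $\sigma$ so that $Z$ is injective on $N_\R=\R^2$. Then it is generic for $\varrho$. By Proposition \ref{p:cross}, after applying spherical twists and rescaling we may assume that all $\OO_x$ are stable of phase $1$ and charge $-1$. In Proposition \ref{p:geom} we then have $b\neq0$. The duality $\mathbb D=\rhom(-,\OO_X)[2]$ acts on families and fixes each $\OO_x$. It takes $\sigma$ to the stability condition with slices $\mathbb D\PP(2-\phi)$ and charge $\overline Z$. So we may assume $b<0$. Then the heart is $\coh(X)$, and $Z(r,0,a)=rz-a$ with $\Im z>0$. Its stable objects of positive rank are exactly the Gieseker stable sheaves. Up to sign $v=(r,0,-k)$ with $r,k>0$ coprime. A perfect complex whose derived fibres are sheaves is a flat sheaf, so Proposition \ref{p:ergodic} applies. A small deformation of $M_0$ is again symplectic.

In both cases we have (1), together with a deformation to one of the spaces $M_H(u')$ of Theorem \ref{t:yos}. The two maps $\lambda$ correspond, up to sign, under an isometry of Mukai spaces. This isometry is integral. Indeed, apart from $\mathbb D$, it is induced by a kernel which becomes an ordinary topological K-theory class after tensoring with the twisted line bundle of Proposition \ref{p:inst}. As the lattices are unimodular, it identifies them. This proves (2).

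For (3) we must show that $M_\sigma(v)$ is not projective. For a K3 surface its N\'eron--Severi lattice is $v^\perp\cap N$, which is negative semi-definite. For a torus it parametrizes (twisted) sheaves $E$ of rank $r>0$ on a non-projective torus $Y$. The map $L\mapsto E\otimes L$ from $\hat Y$ is finite, since $\det(E\otimes L)=\det E\otimes L^r$. But $\hat Y$ is not projective.
\end{proof}

\section{The K\"ahler Classes}
A central charge can be written as $Z_\Omega$ for many $\Omega$, because $N$ does not span $\tH^{1,1}$. Each choice gives an analogue of the divisor class of \cite{BM14a}.

\begin{thm}\label{t:class}
In Theorem \ref{t:main}, suppose $X$ is not projective and $Z=Z_\Omega$ with $\Omega\in\Pi^+$. Put $x_\Omega=\Im(-\Omega/Z(v))\in v^\perp$. Then $\ell_\Omega=\lambda(x_\Omega)$ is a K\"ahler class on $M_\sigma(v)$.
\end{thm}
\begin{proof}
The class $\ell_\Omega$ is unchanged by shifting the family or rescaling $\Omega$. Any $\Omega$ spanning a positive plane can be rescaled so that $\langle\Omega,\varrho\rangle=-1$. Then $\Im\Omega=(0,\omega,b)$ with $\omega^2>0$. By continuity, $\Omega\in\Pi^+$ if and only if $\omega$ lies in the positive cone.

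\claim{1}{In the situation of Proposition \ref{p:align}, suppose $\Phi$ preserves $\Pi^+$. Then $\ell_\Omega$ is K\"ahler on $M_\sigma(u)$.}
Normalize so that $Z(w)=-1$, and write $\Im\Phi^{-1}(\Omega)=(0,\omega,b)$. Then $\omega$ lies in the positive cone. It is positive on curves by Proposition \ref{p:geom}, and so is K\"ahler. The stable objects are the shifts $E[1]$ of $\mu_\omega$-stable bundles of slope $b$, so $\ell_\Omega$ is a positive multiple of the K\"ahler class in Proposition \ref{p:inst}.

\claim{2}{The transforms constructed in section 2 preserve $\Pi^+$.}
A spherical twist acts as a reflection which fixes a positive plane. Let $\Phi$ be the transform of Proposition \ref{p:partner}, and put $\Omega=e^{\beta+i\omega}$. By Claim 1 for the identity, $\ell_\Omega$ is K\"ahler on $Y=M_\sigma(w)$. For $\delta\in H^2(Y)$ we have $\ell_\Omega\cdot\delta=\langle x_\Omega,\Phi(0,\delta,0)\rangle$. So $\ell_\Omega$ is the $H^2$-component of the imaginary part of $\Phi^{-1}(-\Omega/Z(w))$. This vector pairs to $-1$ with $\varrho$, and therefore lies in $\Pi^+$.

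\smallskip
Suppose $\NS(X)\neq0$. By Proposition \ref{p:dense} and the two claims, $\ell_{\Omega'}$ is K\"ahler for a dense set of $\Omega'$ near $\Omega$. The map $\Omega'\mapsto x_{\Omega'}$ to $v^\perp\cap\tH^{1,1}$ is open. So the convex set of $x$ with $\lambda(x)$ K\"ahler is dense in a neighbourhood of $x_\Omega$, and hence contains $x_\Omega$.

Now suppose $\NS(X)=0$, and reduce to $v=(r,0,-k)$ as in the proof of Theorem \ref{t:main}. Duality replaces $\Omega$ by $\overline\Omega{}^\vee\in\Pi^+$ and preserves $\ell_\Omega$. On a torus we may also assume $r\leq k$. Indeed, the Poincar\'e transform exchanges $r$ and $k$, and it preserves $\Pi^+$ because it takes $e^{i\omega}$ to a multiple of $e^{i\omega'}$ with $\omega'$ K\"ahler. Then $x_\Omega$ lies in the convex cone
\[C=\{(\epsilon r,-\eta,\epsilon k):\ \epsilon>0,\ \eta^2>\epsilon^2v^2,\ \eta\text{ in the positive cone}\}.\]
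Here $\epsilon>0$ because $\langle x_\Omega,\varrho\rangle=\Im(1/Z(v))<0$, and the sign of $\eta$ can be checked at $\Omega=e^{i\omega}$. We show that all of $\lambda(C)$ is K\"ahler on $M=M_t$, for small $t$ as in Proposition \ref{p:ergodic}.

Let $K$ be a fibre of the Albanese map of $M$, so that $K=M$ for a K3 surface. For a torus with $n=1$ it is a point. Otherwise $K$ is irreducible symplectic, and $x\mapsto\lambda(x)|_K$ multiplies the quadratic forms by a positive constant. It is enough to know this at $t=0$. For a K3 surface it is Theorem \ref{t:yos}. For a torus it is \cite[Theorem 0.2]{Yos01} if $n\geq3$. If $n=2$ then $r=1$, $K$ is the Kummer surface and the constant is $2$.

On $K_0$ the class $\lambda(\epsilon r,-H,\epsilon k)$ is ample for small $\epsilon>0$ \cite[\S8.1]{HL10}. So for small $t$ some element of $\lambda(C)$ is K\"ahler on $K$, and all of $\lambda(C)$ lies in the positive cone of $K$. The degree of $\lambda(x)$ on a curve is the pairing of $x$ with an element of $N_\Q$. So it is a constant multiple of $\epsilon$, and it is positive on all of $C$. By the Huybrechts--Boucksom criterion \cite{Bou01}, a class in the positive cone which is positive on rational curves is K\"ahler. This finishes the K3 case.

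For a torus, translating and twisting gives a finite \'etale cover $K\times X\times\hat X\to M$, as it does at $t=0$. Since $K$ is simply connected, it remains to check positivity on $X\times\hat X$. Let $p$ be the first Chern class of the Poincar\'e bundle, and let $-\hat\eta$ be the cohomological transform of $\eta$. The family over $X\times\hat X$ has Chern character $(r-k[\Delta])e^{p}$, so $\lambda(x)$ pulls back to $k\eta+r\hat\eta+\epsilon rk\,p$. In an $\eta$-orthonormal basis and its dual, this Hermitian form is two copies of
\[\begin{pmatrix}k&\pm\epsilon rk\\ \pm\epsilon rk&r\eta^2/2\end{pmatrix}.\]
The determinant is $rk(\eta^2-\epsilon^2v^2)/2>0$, so the form is positive definite.
\end{proof}

\begin{cor}\label{c:models}
Let $X$ be a non-projective K3 surface and $v$ primitive with $v^2>0$. The manifolds $M_\sigma(v)$, for generic $\sigma\in\Stab^\dagger(X)$, are bimeromorphic to each other. Every compact hyperk\"ahler manifold bimeromorphic to them is isomorphic to one of them.
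\end{cor}
\begin{proof}
We use two results from \cite{Mar11}. The lattice $H^2$ of a manifold of K3$^{[n+1]}$-type has a deformation invariant orbit of embeddings in the Mukai lattice, given by $\lambda^{-1}$ for the spaces of Theorem \ref{t:yos}. An isometry respecting these orbits is a parallel transport operator exactly when it preserves orientation \cite[\S9]{Mar11}. Secondly, two such manifolds related by a parallel transport Hodge isometry are bimeromorphic, and they are isomorphic if it takes a K\"ahler class to a K\"ahler class \cite[Theorem 1.3]{Mar11}.

By the proof of Theorem \ref{t:main}, $\lambda_\sigma^{-1}$ lies in the distinguished orbit for every generic $\sigma$. So one of $\pm\lambda_{\sigma'}\lambda_\sigma^{-1}$ is a parallel transport Hodge isometry. This gives the first statement.

Now fix a generic $\sigma$ whose charge comes from $\Pi^+$, and let $M'$ be bimeromorphic to $M_\sigma(v)$. A very general K\"ahler class on $M'$ corresponds to some $\lambda_\sigma(x)$ in the positive cone, with $x^\perp\cap N=\Z v$. Put $\Omega=-v+ix$, so that $x_\Omega=x/v^2$. By Theorem \ref{t:class} for $\sigma$, this $\Omega$ lies in $\Pi^+$ and not in its conjugate. It is orthogonal to no root. So Proposition \ref{p:exist} gives $\sigma'\in\Stab^\dagger(X)$ with charge $Z_\Omega$, and $\sigma'$ is generic for $v$. By Theorem \ref{t:class}, $\lambda_{\sigma'}(x)$ is K\"ahler. The Hodge isometry $H^2(M')\to H^2(M_{\sigma'}(v))$ thus takes a K\"ahler class to a K\"ahler class. In particular it preserves orientation, so $M'\cong M_{\sigma'}(v)$.
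\end{proof}

\section{Examples}
\subsection{Gieseker chambers}
Let $X$ be non-projective and let $v=(r,c,a)$ be primitive, with $r>0$ and $v^2>0$. Let $\omega$ be a K\"ahler class for which all Gieseker semistable sheaves of class $v$ are stable. Scale it so that $\omega^2>4$, and put $\sigma_0=\sigma_{c/r,\omega}$. Then $\PP_0(1)$ consists of the complexes $e$ with $E^{-1}$ slope semistable of slope $\mu_\omega(v)$ and $E^0$ of finite length. Deform the charge to $Z_0+i\epsilon\psi$, where $\epsilon>0$ is small and
\[\psi(e)=\chi(e)-\rk(e)\chi(v)/r.\]
By (S2), an object of $\PP_0(1)$ of class $-v$ becomes stable exactly when $\psi<0$ on its proper non-zero quotients, and similarly for semistability. This forces it to be a shifted sheaf $E[1]$. Its quotients are the $Q[1]\in\PP_0(1)$ with a map $E\to Q$ whose cokernel has finite length. So the condition is Gieseker stability of $E$. Thus the spaces of \cite{PT17,Per19,LS26} with $v^2>0$ are instances of Theorem \ref{t:main}.

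\subsection{Points on an elliptic curve}
There are other chambers, already in rank one. Let $X$ be a non-projective torus containing an elliptic curve $F$, and let $v=(1,0,-n)$. The translates of $F$ play the part of the theta divisors in \cite{MM11}. A subscheme $W\subset F$ of length $n$ gives an exact sequence
\[0\to\OO_X(-F)\to\mathcal I_W\to\OO_F(-W)\to0.\]
Fix $d>2$. Scaling down a K\"ahler class and adding a multiple of $F$, we find K\"ahler classes $\omega$ with $\omega^2=2d$ and $\epsilon=\omega F$ arbitrarily small. Take $\beta=-\omega$. The sequence lies in the heart when $\epsilon<2d$, and
\[Z(\mathcal I_W)=n+2di,\qquad Z(\OO_F(-W))=n-\epsilon+i\epsilon.\]
So $\mathcal I_W$ is unstable once $\epsilon<2dn/(n+2d)$. For generic $\sigma$ near such a point, the stable objects are no longer the twisted ideal sheaves parametrized by $\Hilb^nX\times\hat X$. By Theorem \ref{t:main} they still form a non-projective compact hyperk\"ahler manifold of dimension $2n+2$.

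\end{document}
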